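# Degrees, supports and positivity of triangular bases of quantum cluster algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li proved that, in a bipartite skew-symmetric seed, the Laurent coefficients of a triangular basis element are symmetric and unimodal, with degree bounded by an explicit quadratic function. We prove this in every seed of every skew-symmetric quantum cluster algebra with a reddening sequence. We also decide when the bound is attained, and show that the Laurent coefficients and structure constants are nonnegative. For all acyclic skew-symmetrizable seeds we determine the supports and degrees exactly. This proves the support conjecture of Lee, Li, Rupel and Zelevinsky.

## 1. Introduction

### 1.1. Notation

A quantum seed consists of an $m\times n$ integer matrix $\tilde B=(b_{ij})$ and an integral skew form $\Lambda$ on $\mathbb Z^m$. The columns $b_k$ satisfy $\Lambda(b_k,x)=d_kx_k$ for positive integers $d_k$. Let $B$ be the top square block of $\tilde B$. We call the seed *skew-symmetric* if all $d_k=1$.

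The quantum torus has product $X^xX^y=t^{\Lambda(x,y)}X^{x+y}$. The bar involution fixes each $X^x$ and inverts $t$. Write $\mathbf e_i$ for the unit vectors, $Y^v=X^{\tilde Bv}$, $Y_k=X^{b_k}$, $|v|=\sum v_i$ and $g\cdot v=\sum_{i\le n}g_iv_i$. Put
$$\omega_{ij}=d_i[-b_{ij}]_+,\qquad \langle x,y\rangle=\sum_i d_ix_iy_i-\sum_{i,j}\omega_{ij}x_iy_j,\qquad f_g(v)=-\sum_i d_ig_iv_i-\langle v,v\rangle ,$$
with all indices at most $n$. Then $\Lambda(\tilde Bx,\tilde By)=\langle x,y\rangle-\langle y,x\rangle$.

Let $\Gamma$ be the quiver with vertices $(i,r)$, $r\in\mathbb Z/d_i$, and, when $\omega_{ij}>0$, one arrow $(i,s)\to(j,s)$ for each $s\in\mathbb Z/\omega_{ij}$. This makes sense because $d_i$ and $d_j$ divide $\omega_{ij}$. Adding $1$ to $r$ and $s$ defines an automorphism $\sigma$. We identify $\mathbb N^n$ with the $\sigma$-invariant dimension vectors. On these, $\langle\,,\rangle$ is the Euler form of $\Gamma$.

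**The Berenstein–Zelevinsky basis.** Suppose the seed is acyclic, numbered so that $b_{ij}\le0$ for $i<j$. For $a\in\mathbb Z^m$ put
$$u=u(a)=([-a_k]_+)_{k\le n},\qquad g=g(a)=a+\sum_ku_k[-b_k]_+ .$$
Let $X_k'=X^{-\mathbf e_k+[-b_k]_+}+X^{-\mathbf e_k+[b_k]_+}$. The standard monomial $E_a$ is $X^{a+u}(X_1')^{u_1}\cdots(X_n')^{u_n}$, rescaled so that $X^g$ has coefficient $1$. The triangular basis element $C_a$ is the unique bar-invariant element of $E_a+\bigoplus_{a'} t\mathbb Z[t]E_{a'}$ [BZ].

**Qin's basis.** Suppose the seed has a reddening sequence, that is, a mutation sequence after which all $c$-vectors are negative. Fei and Liu [FL] proved that the upper cluster algebra, with frozen variables inverted, then has a common triangular basis in the sense of [Q1]. In each seed it is indexed as $\{L_g\}_{g\in\mathbb Z^m}$ and has the following properties.

- **(T1)** $L_g=\sum_{v\in\mathbb N^n}e_vX^{g+\tilde Bv}$ is bar-invariant, $e_v\in\mathbb Z[t^{\pm1}]$, and $e_0=1$.
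- **(T2)** The basis contains the cluster monomials, with arbitrary frozen exponents.
- **(T3)** $t^{-\Lambda(g,\mathbf e_i)}L_gX^{\mathbf e_i}\in L_{g+\mathbf e_i}+\sum_{v\ne0}t\mathbb Z[t]\,L_{g+\mathbf e_i+\tilde Bv}$.

Here (T3) is the bar conjugate of the usual statement about left multiplication. For acyclic quivers, $C_a=L_{g(a)}$ [Q2].

### 1.2. Previous results

For bipartite skew-symmetric seeds with principal quantization, Li [L2] proved that $e_v$ is symmetric and unimodal and that $\deg e_v\le f_g(v)$. He left the exact support open.

In rank two, Lee, Li, Rupel and Zelevinsky conjectured the exact support [LLRZ, Conjecture 11]. Li [L1] proved the skew-symmetric case, with exact degrees, and also treated all rank-two cluster monomials.

In arbitrary skew-symmetric seeds, Davison [D] proved positivity and unimodality for cluster monomials. Positivity of the whole triangular basis was known for particular families, notably acyclic quivers [N, KQ] and families from symmetric Lie theory [Q1, Q3]. The general theorem of [FL] gives existence of the basis.

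### 1.3. New results

For a skew-symmetric seed and $g\in\mathbb Z^m$, choose $w,w'\in\mathbb N^n$ with $w_i-w_i'=g_i$. A *framed representation* is a representation $V$ of $\Gamma$ with linear maps $\xi_i:W_i\to V_i$ and $\eta_i:V_i\to W_i'$, where $W_i,W_i'$ are fixed spaces of dimensions $w_i,w_i'$. It is *stable* if $\ker\eta$ contains no nonzero subrepresentation. The stable framed representations of dimension $v$ have a smooth moduli space $\mathcal M_v$, which is empty or of dimension
$$\delta_v=(w+w')\cdot v-\langle v,v\rangle .$$

**Theorem 1.** *Consider any skew-symmetric seed with a reddening sequence, and write $L_g=\sum e_vX^{g+\tilde Bv}$.*

*(a) In $\ell$-adic cohomology over $\overline{\mathbb F}_q$,*
$$e_v=\sum_k\operatorname{rank}\big(H_c^{\delta_v+k}(\mathcal M_v)\to H^{\delta_v+k}(\mathcal M_v)\big)\,t^k .$$

*(b) The coefficient $e_v$ is a sum of polynomials $t^r+t^{r-2}+\dots+t^{-r}$ with $0\le r\le f_g(v)$ and $r\equiv f_g(v) \pmod 2$. So it is nonnegative, symmetric and unimodal, of degree at most $f_g(v)$.*

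*(c) Suppose $e_v\ne0$. Then $\deg e_v=f_g(v)$ if and only if the full subquiver on $\{i:v_i>0\}$ is acyclic. In that case $e_v$ is monic.*

*(d) The structure constants of $\{L_g\}$ lie in $\mathbb N[t^{\pm1}]$.*

Now allow arbitrary $d_i$. For $0\le v\le u$ let $\mathrm{Gr}_{v,u}=\prod_x\mathrm{Gr}(v_x,\mathbb C^{u_x})$, the product being over the vertices of $\Gamma$. Let $\mathcal S_x,\mathcal Q_x$ be the tautological sub- and quotient bundles, and put $\mathcal N=\bigoplus_{x\to y}\mathcal S_x^*\otimes\mathcal Q_y$. For a $\sigma$-equivariant bundle $\mathcal V$ with Euler class $\operatorname{eu}\mathcal V$, define
$$A=H^*(\mathrm{Gr}_{v,u},\mathbb Q)/\operatorname{Ann}(\operatorname{eu}\mathcal V),\qquad P_{v,u}(\mathcal V)=t^{\operatorname{rk}\mathcal V-\dim \mathrm{Gr}_{v,u}}\sum_k\operatorname{tr}(\sigma\mid A^k)\,t^k .$$

**Theorem 2.** *Consider any acyclic seed, with arbitrary $d_i$ and arbitrary frozen part. Let $u=u(a)$ and $g=g(a)$.*

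*(a) $C_a=\sum_{0\le v\le u}e_vX^{g+\tilde Bv}$ with $e_v=P_{v,u}(\mathcal N)$.*

*(b) $e_v\neq0$ if and only if every complex representation of $\Gamma$ of dimension $u$ has a subrepresentation of dimension $v$. In that case $e_v$ is monic of degree exactly $f_g(v)=\langle v,u-v\rangle$.*

*(c) The support $S(u)=\{v:e_v\ne0\}$ is determined by the recursion*
$$S(u)=\{v:\ 0\le v\le u,\ \ \langle v',u-v\rangle\ge0\text{ for all }v'\in S(v)\}.$$

The condition in (c) is automatic for $v=u$, so this is a recursion on $|u|$.

**Corollary 3** ([LLRZ, Conjecture 11]). *Let $b,c,a_1,a_2$ be positive integers with $ca_1^2-bca_1a_2+ba_2^2\le0$. In the rank-two algebra $\mathcal A(b,c)$, write $C_{(-a_1,-a_2)}=\sum e(p,q)X^{(bp-a_1,cq-a_2)}$. For $0\le p\le a_2$ and $0\le q\le a_1$,*
$$e(p,q)\ne0\iff D(p,q):=ca_1q+ba_2p-bp^2-bcpq-cq^2\ge0 .$$
*In that case $e(p,q)$ is monic of degree $D(p,q)$.*

Seeds that are neither skew-symmetric nor acyclic are not treated.

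**Sources of ideas.** Theorem 2 combines the Fourier-dual picture of [N, KQ] with Lusztig's folding [Lu] and Crawley-Boevey's Chern class criterion [CB]. Multiplicities are computed by intersection forms, as in [CG, Ch. 8].

Theorem 1 uses Hall algebra identities relative to the affine quotient, as in [MR], and mutation of Donaldson–Thomas series, as in [KS, Ke]. Its main point is that no potential is needed: it suffices to retain the perverse constituents supported at the zero representation. As I recall, a related link between spherical shuffle algebras and Donaldson–Thomas series was proposed by Gaiotto, Grygoryev and W. Li. The limit in Proposition 9 is the one used in [FL].

## 2. Multiplicities in the decomposition theorem

We use the decomposition theorem, relative hard Lefschetz and the theory of weights from [BBD]. The coefficient field $\Bbbk$ is $\mathbb Q$ over $\mathbb C$, and $\overline{\mathbb Q}_\ell$ in positive characteristic.

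**Lemma 4.** *Let $K$ be a finite sum of shifted simple perverse sheaves and $S$ an irreducible closed subvariety. Let $IC(S,\mathcal L^k)$ be the part of ${}^pH^kK$ with support exactly $S$. If $i$ is the inclusion of a sufficiently small smooth dense open subset of $S$, then $\mathcal L^k$ is canonically the image of*
$$\mathcal H^{k-\dim S}(i^!K)\to\mathcal H^{k-\dim S}(i^*K).$$

*Proof.* Let $\mathcal P$ be a simple perverse sheaf.

- If its support does not contain $S$, both restrictions vanish after shrinking.
- If its support strictly contains $S$, then $i^*\mathcal P$ lives in degrees $<-\dim S$ and $i^!\mathcal P$ in degrees $>-\dim S$.
- If its support is $S$, the two restrictions agree and live in degree $-\dim S$.

The image in the statement is an additive functor of $K$. Hence the maps $K\leftarrow{}^p\tau_{\le k}K\to{}^pH^k(K)[-k]$ induce isomorphisms on it. ∎

A *cone* is an affine variety with a $\mathbb G_m$-action contracting it to a point $0$. Let $\pi$ be an equivariant projective map to a cone from a smooth variety $M$ of dimension $\delta$, and let $F=\pi^{-1}(0)$. Contraction gives $H^*(M)=H^*(F)$ and $H_F^*(M)=H_c^*(M)$. By Lemma 4, the multiplicity of the skyscraper $\Bbbk_0[-k]$ in $R\pi_*\Bbbk$ is
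$$m_k=\operatorname{rank}\big(H^k_c(M)\to H^k(M)\big)=\dim\ker\big(H^k(M)\to H^k(M\setminus F)\big).\tag{1}$$
Relative hard Lefschetz gives
$$m_{\delta-k}=m_{\delta+k}\ge m_{\delta+k+2}\qquad(k\ge0).\tag{2}$$

## 3. Acyclic seeds

In this section we work over $\mathbb C$.

### 3.1. Preliminaries

Put $\gamma_k=-\mathbf e_k+[-b_k]_+$. With symmetric quantum binomials,
$$(X_k')^{u_k}=\sum_{v_k}{u_k\brack v_k}_{t^{d_k}}X^{u_k\gamma_k+v_kb_k}.$$
For $i<j$ we have $\Lambda(b_i,\gamma_j)=\omega_{ij}$, $\Lambda(\gamma_i,b_j)=0$ and $\Lambda(b_i,b_j)=-\omega_{ij}$. Also $\Lambda(a+u,\tilde Bv)=0$ for $0\le v\le u$. Therefore
$$E_a=\sum_{0\le v\le u}t^{\sum\omega_{ij}v_i(u_j-v_j)}\prod_i{u_i\brack v_i}_{t^{d_i}}X^{g+\tilde Bv}.\tag{3}$$

The pairing $\int xy\operatorname{eu}\mathcal V$ on $A$ is perfect and $\sigma$-invariant. A finite-order rational matrix and its inverse have the same integer trace. So $P_{v,u}(\mathcal V)$ is a bar-invariant element of $\mathbb Z[t^{\pm1}]$. If $\operatorname{eu}\mathcal V\neq0$, then $A^0=\mathbb Q$ with trivial action. Thus
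$$P_{v,u}(\mathcal V)\ne0\iff\operatorname{eu}\mathcal V\ne0,\quad\text{and then it is monic of degree }\dim\mathrm{Gr}_{v,u}-\operatorname{rk}\mathcal V.\tag{4}$$

Let $\Psi_a$ be the right side of Theorem 2(a). We need a slightly larger family. Put $B^\pm=([\pm b_{ij}]_+)_{i,j\le n}$. Call $(g,u,\alpha,\beta)\in\mathbb Z^m\times(\mathbb N^n)^3$ *admissible* if
$$(g_i)_{i\le n}=\alpha+\beta-u+B^-u .$$
For such data define
$$\mathcal N^{\alpha,\beta}=\mathcal N\oplus\bigoplus_x\big((\mathcal S_x^*)^{\oplus\alpha_x}\oplus\mathcal Q_x^{\oplus\beta_x}\big),\qquad \Psi(g,u,\alpha,\beta)=\sum_{0\le v\le u}P_{v,u}(\mathcal N^{\alpha,\beta})X^{g+\tilde Bv}.$$

**Lemma 5.** *For admissible data, $\Psi(g,u,\alpha,\beta)$ is zero or equals $\Psi_{a'}$ for some $a'$ with $|u(a')|\le|u|$.*

*Proof.* Induct on $|u|$. If $u_i(\alpha_i+\beta_i)=0$ for all $i$, the extra summands have rank zero. Take $a_i'=\alpha_i+\beta_i-u_i$ for $i\le n$, and choose the frozen coordinates so that $g(a')=g$.

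Otherwise we restrict to a $\sigma$-stable product of sub-Grassmannians $\iota:Z\to\mathrm{Gr}_{v,u}$. The map $\iota^*$ is surjective, so $\iota_*$ is injective. By the projection formula, for any class $\epsilon$,
$$H^*(\mathrm{Gr}_{v,u})/\operatorname{Ann}([Z]\epsilon)\cong H^*(Z)/\operatorname{Ann}(\iota^*\epsilon).$$

Suppose $u_i,\alpha_i>0$. The Euler class of $\bigoplus_{x\text{ over }i}\mathcal S_x^*$ is the class of $Z=\mathrm{Gr}_{v,u-\mathbf e_i}$, and is zero if $v_i=u_i$. On $Z$ each of these $\mathcal Q_x$ has a trivial line as a summand. So $\Psi=0$ if $\beta_i>0$. If $\beta_i=0$, then
$$\Psi(g,u,\alpha,\beta)=\Psi(g,\ u-\mathbf e_i,\ \alpha-\mathbf e_i+B^-\mathbf e_i,\ \beta).$$

Suppose instead $u_i,\beta_i>0$ and $\alpha_i=0$. The Euler class of $\bigoplus_{x\text{ over }i}\mathcal Q_x$ is the class of the locus $\mathrm{Gr}_{v-\mathbf e_i,u-\mathbf e_i}$ of subspaces containing a fixed line, and is zero if $v_i=0$. There each of these $\mathcal S_x$ has a trivial line as a summand. Hence
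$$\Psi(g,u,\alpha,\beta)=\Psi(g+b_i,\ u-\mathbf e_i,\ \alpha,\ \beta-\mathbf e_i+B^+\mathbf e_i).$$
Both new tuples are admissible, so the induction applies. ∎

### 3.2. Proof of Theorem 2(a)

Let $W_x=\mathbb C^{u_x}$ and $\mathsf E=\bigoplus_{x\to y}\operatorname{Hom}(W_y,W_x)$. For $\zeta\in\mathsf E$, let $I_x$ be the sum of the images of its components with values in $W_x$. Let $K_x$ be the intersection of the kernels of its components defined on $W_x$. The total space of $\mathcal N^*$ is
$$T_v=\{(V,\zeta)\in\mathrm{Gr}_{v,u}\times\mathsf E:\ I_x\subset V_x\subset K_x\text{ for all }x\}.$$
The projection $\pi:T_v\to\mathsf E$ is projective and commutes with $\sigma$. Put $\mathcal F_v=R\pi_*\mathbb Q[\dim T_v]$.

For a $\sigma$-equivariant complex define $\tau(\mathcal F)=\sum_k\operatorname{tr}(\sigma\mid\mathcal H^k(\mathcal F)_0)\,t^{-k}$. The fibre $\pi^{-1}(0)$ is $\mathrm{Gr}_{v,u}$, and $\sigma$ cyclically permutes its $d_i$ factors over $i$. Hence
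$$\tau(\mathcal F_v)=t^{\operatorname{rk}\mathcal N}\prod_i{u_i\brack v_i}_{t^{d_i}},$$
which is the coefficient in (3).

The perverse filtration and the decomposition of ${}^pH^k\mathcal F_v$ by supports are canonical. Supports moved by $\sigma$ contribute trace zero. So the decomposition theorem gives
$$E_a=\sum_{S=\sigma S}\ \sum_{v,k}t^{-k}\,\tau\big(IC(S,\mathcal L^k_{S,v})\big)X^{g+\tilde Bv},\tag{5}$$
where $S$ runs over the finitely many $\sigma$-stable supports that occur.

Fix such an $S$. On a small smooth dense open subset $S^\circ$, the numbers $r_x=\dim I_x$ and $s_x=\operatorname{codim}K_x$ are constant and $\sigma$-invariant, and $I_x\subset K_x$. Put
$$u'=u-r-s,\qquad\alpha=B^-s-r,\qquad\beta=B^+r-s .$$
The induced map $\bigoplus_{x\to y}W_y/K_y\to I_x$ is onto, and $W_y/K_y\to\bigoplus_{x\to y}I_x$ is injective. So $\alpha,\beta\ge0$. A point of $S^\circ$ is determined by the flags $I_x\subset K_x$ and the induced maps, so
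$$\dim S\le\Delta:=\sum_x(r_xu_x'+r_xs_x+u_x's_x)+\sum_{x\to y}r_xs_y .$$

The preimage $\pi^{-1}(S^\circ)$ is empty unless $r\le v\le u-s$. In that range it is a product of Grassmann bundles over $S^\circ$ with fibre $F=\mathrm{Gr}_{v-r,u'}$. The Chern classes of the bundles $V_x/I_x$ trivialize its fibrewise cohomology, compatibly with $\sigma$.

Let $\nu$ be the normal bundle of $\pi^{-1}(S^\circ)$ in $T_v$. By base change and the Thom isomorphism, the map in Lemma 4 is, on stalks,
$$\operatorname{eu}(\nu|_F):H^{k+\dim F-\operatorname{rk}\nu}(F)\to H^{k+\dim F+\operatorname{rk}\nu}(F).\tag{6}$$

Let $\mathcal S_x',\mathcal Q_x'$ be the tautological bundles of $F$. In its K-theory, $\mathcal S_x=\mathcal S_x'+r_x$, $\mathcal Q_x=\mathcal Q'_x+s_x$ and $\mathcal S_x'+\mathcal Q_x'=u_x'$. Thus
$$\begin{aligned}[\nu|_F]&=\sum_x(\mathcal S_x^*\mathcal Q_x-\mathcal S_x'^*\mathcal Q_x')+\sum_{x\to y}\mathcal S_x\mathcal Q_y^*-\dim S\\&=\sum_{x\to y}\mathcal S_x'\mathcal Q_y'^*+\sum_x(\alpha_x\mathcal S_x'+\beta_x\mathcal Q_x'^*)+\Delta-\dim S\\&=[(\mathcal N^{\alpha,\beta})^*]+(\Delta-\dim S).\end{aligned}$$
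So $\operatorname{eu}(\nu|_F)$ is zero if $\dim S<\Delta$, and is $\pm\operatorname{eu}\mathcal N^{\alpha,\beta}$ otherwise.

In the second case (6) shows that the $\mathcal L^k_{S,v}$ are equivariantly constant, with graded trace $P_{v-r,u'}(\mathcal N^{\alpha,\beta})$. Therefore $S$ contributes to (5) either zero or
$$\tau(IC(S))\,\Psi(g+\tilde Br,\ u',\ \alpha+a_+,\ \beta),\qquad a_+=([a_i]_+)_{i\le n}.$$
Adding $a_+$ changes no bundle, because $u'_i=0$ when $a_i>0$. The displayed tuple is admissible, because $(g_i)_{i\le n}=a_+-u+B^-u$ and $B=B^+-B^-$.

The support $S=\{0\}$ contributes $\Psi_a$. For any other $S$ we have $|u'|<|u|$. We also have $\tau(IC(S))\in t\mathbb Z[t]$, since the stalk of $IC(S)$ at $0$ lives in negative degrees. Lemma 5 now gives
$$E_a\in\Psi_a+\sum_{|u(a')|<|u(a)|}t\mathbb Z[t]\,\Psi_{a'} .$$
By induction on $|u|$, $\Psi_a\in E_a+\sum t\mathbb Z[t]E_{a'}$. As $\Psi_a$ is bar-invariant, $\Psi_a=C_a$. ∎

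### 3.3. Proof of Theorem 2(b) and (c)

Representations $M$ of $\Gamma$ on the spaces $W_x$ give sections that generate $\mathcal N$. The zero locus of $M$ is its variety of subrepresentations of dimension $v$. For general $M$, this locus is empty or smooth of the expected dimension, and represents $\operatorname{eu}\mathcal N$.

A nonempty projective subvariety has nonzero class. Having a subrepresentation of dimension $v$ is a closed condition on $M$. So (4) proves (b). The degree is $\dim\mathrm{Gr}_{v,u}-\operatorname{rk}\mathcal N=\langle v,u-v\rangle$. This equals $f_g(v)$ because $-d_ig_i=\langle\mathbf e_i,u\rangle$ whenever $u_i>0$.

Write $v\hookrightarrow u$ for the condition in (b), also for dimension vectors that are not $\sigma$-invariant. Schofield [S, Theorems 3.3 and 5.4] proved that
$$v\hookrightarrow u\iff\langle v',u-v\rangle\ge0\text{ for all }v'\hookrightarrow v .$$
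It remains to see that invariant $v'$ suffice. In a general representation of dimension $v$, the dimension vectors of subrepresentations are exactly the $v'\hookrightarrow v$. The subrepresentations minimizing $\langle\dim(\cdot),u-v\rangle$ are closed under sums, because $\dim(U+U')+\dim(U\cap U')=\dim U+\dim U'$. So there is a unique largest minimizing vector $v'$, and it is $\sigma$-invariant. This proves (c). ∎

### 3.4. Proof of Corollary 3

Here $B=\begin{pmatrix}0&-b\\c&0\end{pmatrix}$, $(d_1,d_2)=(c,b)$, $u=(a_1,a_2)$ and $v=(q,a_2-p)$. With $z=u-v$ we have $D(p,q)=\langle v,z\rangle$, and the hypothesis is $\langle u,u\rangle\le0$. By Theorem 2(b), we only need to show that $\langle v,z\rangle\ge0$ implies $v\in S(u)$.

Suppose not. Then some $v'\in S(v)$ has $\langle v',z\rangle<0$. Put $v''=v-v'$. Then $\langle v'',z\rangle>0$, and $\langle v',v''\rangle\ge0$ by Theorem 2(b). From
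$$\langle x,z\rangle=cx_1(z_1-bz_2)+bx_2z_2$$
we get $v_1'>0$ and $bz_2>z_1\ge0$, and then $v_2''>0$.

For $x_1,y_2>0$, the sign of $\langle x,y\rangle$ is that of $c\,y_1/y_2+b\,x_2/x_1-bc$. This gives two comparisons.

- From $\langle v',z\rangle<0\le\langle v,z\rangle$ we get $v_2'/v_1'<v_2/v_1$, which is equivalent to $v_1''/v_2''<v_1/v_2$.
- From $\langle v',z\rangle<0\le\langle v',v''\rangle$ we get $z_1/z_2<v_1''/v_2''$.

Hence $z_1/z_2<u_1/u_2<v_1/v_2$, and so
$$c\frac{u_1}{u_2}+b\frac{u_2}{u_1}>c\frac{z_1}{z_2}+b\frac{v_2}{v_1}\ge bc .$$
This says $\langle u,u\rangle>0$, a contradiction. ∎

## 4. A generating series for quivers with cycles

From now on all $d_i=1$, and varieties are defined over $\mathbb F_q$.

### 4.1. The skyscraper functional

For a cone $\mathcal X$, let $K(\mathcal X)$ be the Grothendieck group of mixed complexes. It is free on the simple perverse sheaves, each of which is pure [BBD]. A class is determined by its trace functions over all finite extensions of $\mathbb F_q$ [La, Théorème 1.1.2].

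Define an additive map $\operatorname{sk}:K(\mathcal X)\to\mathbb Z[t^{\pm1}]$ by
$$\operatorname{sk}\mathcal P=(-t)^{-k}\dim\mathcal H^0(\mathcal P)_0\qquad(\mathcal P\text{ perverse and pure of weight }k).$$
Such a $\mathcal P$ is geometrically semisimple, so this dimension is the multiplicity of $\Bbbk_0$. The class $\Bbbk(-1)$ on a point, whose trace is $q$, goes to $t^{-2}$. We need three properties.

- **(S1)** $\operatorname{sk}$ is multiplicative on external products. It is unchanged by pushforward along an equivariant map of cones $h$ with $h^{-1}(0)=\{0\}$. Indeed, such a map is finite, so it preserves perversity, purity and the stalk at $0$.
- **(S2)** If $K$ is pure of weight $0$, then $\operatorname{sk}K=\sum m_kt^{-k}$, where $m_k$ is the multiplicity of $\Bbbk_0$ in ${}^pH^kK$. This holds because ${}^pH^kK$ has weight $k$.
- **(S3)** For any morphism $p:Z\to\mathcal X$, we have $\operatorname{sk}(Rp_!\Bbbk)\in t^{-2\dim Z}\mathbb Z[t]$. Indeed, $Rp_!\Bbbk$ has weights $\le0$ and perverse degrees $\le2\dim Z$.

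### 4.2. Hall identities

In the rest of this section, quivers have no loops but may have 2-cycles. We use the Euler form $\langle\,,\rangle$ of the quiver and the product $Y^xY^y=t^{\langle x,y\rangle-\langle y,x\rangle}Y^{x+y}$.

Let $R_v$ be the representation space, $G_v=\prod GL(v_i)$ and $\mathcal X_v=R_v/\!/G_v$. The cone $\mathcal X_v$ parametrizes semisimple representations, and the fibre over $0$ consists of the nilpotent ones [Ki]. Direct sum $\mathcal X_{v''}\times\mathcal X_{v'}\to\mathcal X_{v'+v''}$ is a map as in (S1). Let $\odot$ be the resulting convolution of classes or of functions. Then $\operatorname{sk}$ is multiplicative for $\odot$.

For functions on isomorphism classes of representations over $\mathbb F_q$, put
$$(\varphi*\psi)(M)=\sum_{U\subset M}\varphi(M/U)\psi(U).$$
Let $\int\varphi_v$ be the function on $\mathcal X_v(\mathbb F_q)$ obtained by summing $\varphi$ over the fibres of $R_v\to\mathcal X_v$ and dividing by $|G_v(\mathbb F_q)|$. An extension has the same image in $\mathcal X_v$ as the corresponding direct sum. So counting block triangular matrices gives
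$$\int(\varphi_{v''}*\psi_{v'})=q^{-\langle v'',v'\rangle}\int\varphi_{v''}\odot\int\psi_{v'}.\tag{7}$$

All our counting identities hold over every finite extension of $\mathbb F_q$. They are therefore identities of classes once the $|G_v|$, viewed as polynomials in $\Bbbk(-1)$, are inverted. These polynomials become units of $\mathbb Z((t))$ under $\operatorname{sk}$. Thus
$$\varphi\longmapsto\sum_vt^{-\langle v,v\rangle}\operatorname{sk}\Big(\int\varphi_v\Big)Y^v$$
is multiplicative on functions whose integrals come from such classes. **Let $\mathbb A$ be the image of the constant function $1$.**

Fix a vertex $k$, and put $V_{\rm in}=\bigoplus_{i\to k}V_i$ and $V_{\rm out}=\bigoplus_{k\to j}V_j$. The indicator of the representations supported at $k$ has image $\mathbb E(Y_k)$, where
$$\mathbb E(y)=\sum_{r\ge0}\frac{t^{r^2}y^r}{(1-t^2)\cdots(1-t^{2r})}=\prod_{j\ge0}(1+t^{2j+1}y).$$
Let $\mathbb A^{\rm sur}$ and $\mathbb A^{\rm inj}$ be the images of the indicators of the conditions "$V_{\rm in}\to V_k$ is onto" and "$V_k\to V_{\rm out}$ is injective". The image of the first map and the kernel of the second define canonical two-step filtrations of any representation. Hence
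$$\mathbb A=\mathbb E(Y_k)\,\mathbb A^{\rm sur}=\mathbb A^{\rm inj}\,\mathbb E(Y_k).\tag{8}$$

### 4.3. A cohomological description

Let $R$ be the representation space of a quiver and $G=G_v$. Let $P$ be a Grassmannian of a $G$-module, possibly a point. Let $Z\subset P\times R$ be a $G$-stable vector subbundle, with its map $p:Z\to R/\!/G$. Put
$$s(Z)=t^{\dim Z-\dim G}\,\operatorname{sk}(Rp_!\Bbbk)\big/|G|_{q=t^{-2}} .$$

For a closed invariant subset $C$ of an equivariant vector bundle $E$ over $P$, define the ideal
$$J_G(C,E)=\ker\big(H_G^*(P)=H_G^*(E)\to H_G^*(E\setminus C)\big).$$
It is the image of the equivariant Borel–Moore homology of $C$. Write $J(Z)=J_G(p^{-1}(0),Z)$.

**Lemma 6.** $\ s(Z)=t^{\dim G-\dim Z}\sum_k\dim J(Z)^k\,t^k$.

*Proof.* Add a framing with $w=0$ and $w'=(r,\dots,r)$. Let $Z_r$ be the quotient by $G$ of the set of stable pairs $(z,\eta)$. It is smooth of dimension $\delta=\dim Z-\dim G+r|v|$, and projective over $R/\!/G$ [Ki]. Call this map $\pi$.

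An unstable pair has some $\eta_i$ non-injective. So over each $z$, the unstable locus has codimension at least $r-|v|$. This has two consequences.

First, by (1), the multiplicity $m_k$ for $\pi$ equals $\dim J(Z)^k$ when $r$ is large compared with $k$.

Second, counting points and applying (S3) to the unstable locus shows that $t^{2\delta}\operatorname{sk}(R\pi_*\Bbbk)$ tends $t$-adically to $t^{\dim Z-\dim G}s(Z)$ as $r\to\infty$.

Finally, (S2) and (2) give $t^{2\delta}\operatorname{sk}(R\pi_*\Bbbk)=\sum m_kt^{2\delta-k}=\sum m_kt^k$. ∎

In particular, the coefficient of $Y^v$ in $\mathbb A$ lies in $t^{\langle v,v\rangle}\mathbb Z[[t^2]]$.

**Lemma 7.** *Let $U$ and $H$ be representation spaces of two loop-free quivers on the same spaces $V_i$. Regard $H^*$ as the representation space of the reversed arrows. Let $N\subset P\times H$ be a $G$-stable subbundle, with annihilator $N^\perp\subset P\times H^*$. Then*
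$$s(U\times N)=s(U\times H\times N^\perp),$$
*where the ambient representation spaces are $U\times H$ and $U\times H\times H^*$.*

*Proof.* Call the two bundles $Z$ and $Z'$. Let $\mathsf B\subset G$ be the upper triangular subgroup.

There are no loops, so $H$ has no zero weight and $\operatorname{eu}H\ne0$ in the polynomial ring $H_{\mathsf B}^*(\mathrm{pt})$. The ring $H^*_{\mathsf B}(P)$ is free over this ring and contains $H_G^*(P)$. Hence both factors of $\operatorname{eu}H=\operatorname{eu}(N)\operatorname{eu}(H/N)$ are non-zero-divisors. Also $\dim Z'-\dim Z=2\operatorname{rk}(H/N)$. By Lemma 6 it suffices to prove
$$J(Z')=\operatorname{eu}(H/N)\,J(Z).\tag{9}$$

*Step 1: reduction to flags.* Let $\lambda$ run over the total orders on the union of the standard bases of the $V_i$ that extend the order on each basis. A superscript $\lambda$ denotes the locus where the representation is strictly upper triangular for $\lambda$. A nilpotent representation is conjugate to one of this form. So
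$$\rho:\ \tilde Z_0=\bigsqcup_\lambda G\times_{\mathsf B}Z^\lambda\longrightarrow Z_0=p^{-1}(0)$$
is proper and surjective.

We claim that the equivariant Borel–Moore homologies of $\tilde Z_0$ and $Z_0$ have the same image in $H_G^*(Z)$. Approximate $BG$ by products of Grassmannians, and keep the same letters for the associated spaces. Then $Z$ is a vector bundle over a smooth projective variety, so $H_c^k(Z)$ is pure of weight $k$.

The map $\Bbbk\to R\rho_*\Bbbk$ is injective on $\mathcal H^0$, so its cone has weights $\le0$. Hence the kernel of $H_c^k(Z_0)\to H_c^k(\tilde Z_0)$ has weights $<k$. It follows that the maps from $H^k_c(Z)$ to these two groups have the same kernel. Dualizing proves the claim.

Consequently
$$J(Z)=\sum_\lambda\operatorname{ind}J_{\mathsf B}(Z^\lambda,Z),$$
where $\operatorname{ind}$ is integration along $G/\mathsf B$. The same holds for $Z'$. Since $\operatorname{ind}$ is $H_G^*(P)$-linear, it suffices to compare the two ideals for one $\lambda$.

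*Step 2: one flag.* Write $J$ for $J_{\mathsf B}$, and regard vector spaces as trivial bundles on $P$. For $C\subset E$ and a bundle $E'$ containing $E$ as a subbundle, we have $J(C,E')=\operatorname{eu}(E'/E)J(C,E)$. Also $J(C\times E'',E\times E'')=J(C,E)$ for any $\mathsf B$-module $E''$.

Put $H_1=H^\lambda$. Then $(H^*)^\lambda=H_1^\perp$, again because there are no loops. With $C=N\cap H_1$ and $C'=N^\perp\cap H_1^\perp$, we get
$$J(Z^\lambda,Z)=\operatorname{eu}(U/U^\lambda)J(C,N),\qquad J(Z'^\lambda,Z')=\operatorname{eu}(U/U^\lambda)\operatorname{eu}(H/H_1)J(C',N^\perp).$$

The variety $\{(x,y)\in N\times_PH_1^\perp: y(x)=1\}$ is an affine bundle over $N\setminus C$, and also over $H_1^\perp\setminus C'$. Therefore $J(C,N)=J(C',H_1^\perp)$. Computing $J(C',H^*)$ in two ways now gives
$$\operatorname{eu}(N)\,J(C',N^\perp)=\operatorname{eu}(H_1)\,J(C',H_1^\perp)=\operatorname{eu}(H_1)\,J(C,N).$$
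Multiply by $\operatorname{eu}(H/H_1)$ and cancel $\operatorname{eu}(N)$. This gives
$$\operatorname{eu}(H/H_1)J(C',N^\perp)=\operatorname{eu}(H/N)J(C,N),$$
which proves (9). ∎

## 5. The series $\mathbb A$ determines the triangular basis

We recall the standard factorization of quantum mutation; see [Ke, §§5–6]. For $\varepsilon=\pm1$, let $\phi_\varepsilon$ be the monomial isomorphism from the torus of the seed mutated at $k$ to the original torus. It sends $\mathbf e_k$ to $-\mathbf e_k+[-\varepsilon b_k]_+$ and fixes the other $\mathbf e_i$. Then
$$\phi_\varepsilon(Y_k')=Y_k^{-1},\qquad\phi_\varepsilon(Y_j')=Y^{\mathbf e_j+[\varepsilon b_{kj}]_+\mathbf e_k}\quad(j\ne k).$$
Mutation is $\phi_\varepsilon$ followed by conjugation by $\mathbb E(Y_k^\varepsilon)^\varepsilon$.

Take a reddening sequence of length $l$. Let $c_s$ be the $c$-vector mutated at step $s$, and $\varepsilon_s$ its sign. The composite $\phi_{\varepsilon_1}\cdots\phi_{\varepsilon_s}$ sends the $Y$-variables of the $s$-th seed to the $Y^c$, for $c$ the $c$-vectors of that seed. The cluster monomials of the last seed are the elements $\mathbb E_\bullet X^g\mathbb E_\bullet^{-1}$ with $g_1,\dots,g_n\le0$, where
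$$\mathbb E_\bullet=\mathbb E(Y^{\varepsilon_1c_1})^{\varepsilon_1}\cdots\mathbb E(Y^{\varepsilon_lc_l})^{\varepsilon_l}.$$

**Proposition 8.** $\ \mathbb A_\Gamma=\mathbb E_\bullet$.

*Proof.* Form $\tilde\Gamma$ by adding an arrow $i\to j$ for each path $i\to k\to j$ and reversing the arrows at $k$. It has no loops, and deleting its 2-cycles gives the mutated quiver $\Gamma'$. By Lemma 7 with $P$ a point and $N=0$, deleting a 2-cycle does not change $\mathbb A$. By (8), $\mathbb A^{\rm inj}_{\tilde\Gamma}=\mathbb A^{\rm inj}_{\Gamma'}$.

Fix the spaces $V_i$ for $i\ne k$, and let $U$ be the representation space of $\Gamma\setminus k$. With $V_{\rm in}$ and $V_{\rm out}$ taken in $\Gamma$, put
$$H=\operatorname{Hom}(V_{\rm in},V_{\rm out}),\qquad v_k'=\dim V_{\rm in}-v_k,\qquad P=\mathrm{Gr}(v_k',V_{\rm in}).$$
Let $N$ have fibre $\operatorname{Hom}(V_{\rm in}/S,V_{\rm out})$ at $S\in P$. Then $N^\perp$ has fibre $\operatorname{Hom}(V_{\rm out},S)$.

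The surjective locus for $\Gamma$ is a principal $GL(v_k)$-bundle over $U\times N$. The injective locus for $\tilde\Gamma$ is a principal $GL(v_k')$-bundle over $U\times H\times N^\perp$. In both cases, composing arrows through $k$ gives a map of affine quotients as in (S1), if composites are given weight $2$. So the corresponding coefficients are $s(U\times N)$ and $s(U\times H\times N^\perp)$. Lemma 7 gives the first identity below, and exchanging $\Gamma$ and $\Gamma'$ gives the second:
$$\mathbb A_\Gamma^{\rm sur}=\phi_+(\mathbb A^{\rm inj}_{\Gamma'}),\qquad \mathbb A_\Gamma^{\rm inj}=\phi_-(\mathbb A^{\rm sur}_{\Gamma'}).\tag{10}$$

Let $\mathbb A_s$ be the series of the $s$-th seed, transported by $\phi_{\varepsilon_1}\cdots\phi_{\varepsilon_s}$. It is supported in the simplicial cone spanned by the $c$-vectors of that seed. By induction on degree in this cone, it factors uniquely as $\mathbb A_s^+\mathbb A_s^-$. Here both factors have constant term $1$, and their other exponents have coordinate sum $>0$ and $\le0$ respectively.

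By (8) and (10), there is a series $\Theta$ supported in both the $(s-1)$-th and the $s$-th cone such that
$$\begin{aligned}&\mathbb A_{s-1}=\mathbb E(Y^{c_s})\Theta,&&\mathbb A_s=\Theta\,\mathbb E(Y^{-c_s})&&\text{if }\varepsilon_s=1,\\&\mathbb A_{s-1}=\Theta\,\mathbb E(Y^{c_s}),&&\mathbb A_s=\mathbb E(Y^{-c_s})\Theta&&\text{if }\varepsilon_s=-1.\end{aligned}$$
Factor $\Theta$ within the intersection of the two cones. In both cases we get
$$\mathbb A_{s-1}^+=\mathbb E(Y^{\varepsilon_sc_s})^{\varepsilon_s}\mathbb A_s^+ .$$
Since $\mathbb A_0^+=\mathbb A_\Gamma$ and $\mathbb A_l^+=1$, the result follows. ∎

**Proposition 9.** *The element $L_g$ is the unique bar-invariant series $\sum_{v\ge0}e_vX^{g+\tilde Bv}$, with $e_v\in\mathbb Z[t^{\pm1}]$, such that*
$$\mathbb A^{-1}L_g\in X^g+\sum_{v\ne0}t\mathbb Z[[t]]\,X^{g+\tilde Bv}.\tag{11}$$
*In particular, $\mathbb A^{-1}=\sum A'_vY^v$ with $A'_v\in t\mathbb Z[[t]]$ for $v\ne0$.*

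*Proof.* Let $h=r(\mathbf e_1+\dots+\mathbf e_n)$ with $r$ large. By (T2) and Proposition 8, $L_{g-h}=\mathbb AX^{g-h}\mathbb A^{-1}$. Hence
$$t^{-\Lambda(g,h)}L_{g-h}X^h=\mathbb AX^g\sum_vt^{2r|v|}A'_vY^v .$$
The right side tends to $\mathbb AX^g$ as $r\to\infty$, $t$-adically in each coefficient.

Iterating (T3), and using $\Lambda(\tilde Bv,\mathbf e_i)=v_i\ge0$, shows that the left side lies in $L_g+\sum_{v\neq0} t\mathbb Z[t]L_{g+\tilde Bv}$. Each coefficient in the $L$-expansion of a series is a fixed linear combination of finitely many of its Laurent coefficients. We may therefore pass to the limit:
$$\mathbb AX^g\in L_g+\sum_{v\ne0}t\mathbb Z[[t]]\,L_{g+\tilde Bv}.$$
Inverting this unitriangular system gives (11).

If two solutions differed, their difference at a minimal $v$ would be a nonzero bar-invariant element of $t\mathbb Z[t]$, which is impossible. The last assertion is the case $L_0=1$. ∎

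## 6. Proof of Theorem 1

Framed representations are representations of a quiver with one extra vertex of dimension $1$. Let $\mathcal X_v^{\rm fr}$ be their affine quotient by $G_v$. The map $\pi_v:\mathcal M_v\to\mathcal X^{\rm fr}_v$ is projective [Ki].

For a framed representation $M$, let $M'$ be the subrepresentation generated by $\operatorname{im}\xi$. Let $M''$ be the largest subrepresentation in $\ker\eta$. Then $M$ is stable when $M''=0$, and simple when also $M'=M$. The simple ones form a smooth open subset of $\mathcal X_v^{\rm fr}$, which is empty or of dimension $\delta_v$. Let $j_v$ be its inclusion.

### 6.1. A graded module

Direct sum with an unframed representation defines $\odot$ as before. Let $\mathcal K$ be the quotient of $\bigoplus_vK(\mathcal X_v^{\rm fr})[t^{\pm1}]$ by the relations
$$\mathcal P\odot\mathcal Q=\operatorname{sk}(\mathcal Q)\,\mathcal P\qquad(\mathcal P\text{ framed},\ \mathcal Q\text{ unframed}).$$

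Give $t$ degree $1$, and give a simple perverse sheaf of weight $k$ degree $-k$. The direct sum map is finite, so the relations for simple $\mathcal P,\mathcal Q$ are homogeneous. For the same reason they are preserved by Verdier duality combined with $t\mapsto t^{-1}$. Thus $\mathcal K$ is graded and has a duality that reverses degrees. By (S1), $\operatorname{sk}$ descends to $\mathcal K$. Allowing infinite sums in positive degrees gives a $\mathbb Z((t))$-module $\hat{\mathcal K}\supset\mathcal K$.

Define
$$\Pi_v=t^{\delta_v}[R\pi_{v*}\Bbbk],\qquad\rho_v=t^{\delta_v}[j_{v!}\Bbbk],\qquad\Pi=\sum_v\Pi_vX^{g+\tilde Bv}.$$
Put $\mathsf I_v=t^{\delta_v}\big[IC(\mathcal X_v^{\rm fr})[-\delta_v]\big]$ if simple framed representations of dimension $v$ exist, and $\mathsf I_v=0$ otherwise. Both $\Pi_v$ and $\mathsf I_v$ are self-dual, and $\mathsf I_v$ has degree $0$.

Apart from the intermediate extension, all perverse constituents of $j_{v!}\Bbbk[\delta_v]$ have weight $<\delta_v$ [BBD, §§5.3–5.4]. So
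$$\rho_v\in\mathsf I_v+\mathcal K_{>0}.\tag{12}$$

**Proposition 10.** $\ \Pi=\sum_v\mathsf I_v\,L_{g+\tilde Bv}$.

*Proof.* Let $\mu$ be the inverse of the function $1$ for $*$. By (7), its integrals come from classes, and its series is $\mathbb A^{-1}$. For framed $M$ consider
$$\theta(M)=\sum_{U\supset M',\ U\cap M''=0}\mu(M/U),$$
the sum over the stable framed subrepresentations $U$.

If $M'\cap M''\ne0$, the sum is empty. Otherwise write the indicator of $U\cap M''=0$ as $\sum_{T\subset U\cap M''}\mu(T)$, and sum over $U$ first. This gives
$$\theta(M)=\sum_{T\subset M'',\ M'+T=M}\mu(T).$$
So $\theta(M)=\mu(M'')$ if $M=M'\oplus M''$, and $\theta(M)=0$ otherwise. The representations of the first kind are exactly the direct sums of a simple framed representation and an unframed one, and their decomposition is canonical.

Now integrate $\theta$ in two ways. The count in (7) acquires a factor $q^{w'\cdot v''}$ from extending $\eta$. Therefore
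$$\sum_{v'+v''=v}q^{w'\cdot v''-\langle v'',v'\rangle}[R\pi_{v'*}\Bbbk]\odot\int\mu_{v''}=\sum_{v'+v''=v}[j_{v'!}\Bbbk]\odot\int\mu_{v''}.$$
Put $\kappa=(w+w')\cdot v''-\langle v',v''\rangle-\langle v'',v'\rangle$. Then
$$\delta_v=\delta_{v'}-\langle v'',v''\rangle+\kappa,\qquad\kappa-2w'\cdot v''+2\langle v'',v'\rangle=\Lambda(\tilde Bv'',g+\tilde Bv').$$
Multiplying by $t^{\delta_v}$ and passing to $\hat{\mathcal K}$, we obtain
$$\mathbb A^{-1}\Pi=\sum_{v',v''}t^\kappa A'_{v''}\,\rho_{v'}\,X^{g+\tilde B(v'+v'')}.\tag{13}$$

If $\rho_{v'}\neq0$, there is a simple framed representation $V$ of dimension $v'$. For it, $W_i\oplus\bigoplus_{j\to i}V_j\to V_i$ is onto and $V_i\to W_i'\oplus\bigoplus_{i\to j}V_j$ is injective. So $w_i\ge\langle v',\mathbf e_i\rangle$ and $w_i'\ge\langle\mathbf e_i,v'\rangle$, which gives $\kappa\ge0$. By (12) and Proposition 9, the coefficient of $X^{g+\tilde Bv}$ in (13) lies in $\mathsf I_v+\hat{\mathcal K}_{>0}$.

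By (T1), we can write $\Pi=\sum c_vL_{g+\tilde Bv}$ with self-dual $c_v\in\mathcal K$. By (11), the same coefficient of $\mathbb A^{-1}\Pi$ lies in $c_v+\sum_{v'<v}t\mathbb Z[[t]]\,c_{v'}$. Inductively, $c_{v'}=\mathsf I_{v'}$ has degree $0$ for $v'<v$. So $c_v-\mathsf I_v$ is self-dual and lies in $\mathcal K_{>0}$. It is therefore zero. ∎

### 6.2. Parts (a), (b) and (c)

We have $\operatorname{sk}\mathsf I_0=1$. For $v\ne0$ the point $0$ is not a simple framed representation, so $\operatorname{sk}\mathsf I_v=0$. Apply $\operatorname{sk}$ to Proposition 10 and use (S2):
$$e_v=\operatorname{sk}\Pi_v=\sum_km_kt^{\delta_v-k},$$
where the $m_k$ are the multiplicities for $\pi_v$. By (1) and (2), this proves (a) and shows that $e_v$ is a sum of polynomials $t^r+t^{r-2}+\dots+t^{-r}$.

For the parity, consider the substitution
$$t\mapsto-t,\qquad Y^v\mapsto(-1)^{\langle v,v\rangle}Y^v,\qquad X^{g+\tilde Bv}\mapsto(-1)^{f_g(v)}X^{g+\tilde Bv}.$$
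It is compatible with left multiplication by the $Y^v$, and it fixes $\mathbb A$ by Lemma 6. By the uniqueness in Proposition 9, it fixes $L_g$. So only $r\equiv f_g(v)\pmod 2$ occur.

For the degree, assume $e_v\ne0$ and let $F=\pi_v^{-1}(0)$. On $F$ the invariant $\eta\gamma\xi$ vanishes for every path $\gamma$. So $M'\subset M''=0$, that is, $\xi=0$. The locus $\{\xi=0\}\subset\mathcal M_v$ is smooth and irreducible of dimension $\delta^0=w'\cdot v-\langle v,v\rangle$. Since $m_k\le\dim H^k(F)$,
$$\deg e_v\le2\dim F-\delta_v\le2\delta^0-\delta_v=f_g(v).$$
This completes (b).

Suppose the support of $v$ contains an oriented cycle. The trace along a shortest such cycle vanishes on $F$, but not identically on $\{\xi=0\}$. So $\dim F<\delta^0$, and the inequality is strict.

Suppose instead that the support is acyclic. Then $F=\{\xi=0\}$ is smooth, projective and connected. By (1), the $m_k$ are the graded dimensions of a nonzero ideal of $H^*(F)$. By Poincaré duality this ideal contains the top class, so $m_{2\delta^0}=1$. This proves (c).

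### 6.3. Part (d)

Choose framings $(w^1,w'^1)$ and $(w^2,w'^2)$ for $g^1$ and $g^2$, and use their direct sum for $g=g^1+g^2$. Let $\mathbb G_m$ act with weight $0$ on $W^1,W'^1$ and with weight $1$ on $W^2,W'^2$.

Let $\iota:\mathcal X^+\to\mathcal X_v^{\rm fr}$ be the closed locus of points that have a limit under this action as the parameter tends to $0$. Let $\lim:\mathcal X^+\to\mathcal X_v^{\rm fr}$ be the limit map. Define
$$\chi(\mathcal P)=\operatorname{sk}\big(R{\lim}_!\,\iota^*\mathcal P\big).$$

The direct sum map is finite and equivariant, with trivial action on the unframed factor. It is therefore compatible with attracting loci and limits. Base change gives $\chi(\mathcal P\odot\mathcal Q)=\chi(\mathcal P)\operatorname{sk}\mathcal Q$, so $\chi$ descends to $\mathcal K$.

By Braden's theorem [Br], the hyperbolic restriction $R{\lim}_!\,\iota^*$ takes pure equivariant complexes to pure complexes of the same weight. Hence $\chi(\mathsf I_v)\in\mathbb N[t^{\pm1}]$ by (S2).

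A fixed point of $\mathcal M_v$ is a representation graded by weights, and stability excludes weights other than $0$ and $1$. So the fixed locus is $\bigsqcup_{v^1+v^2=v}\mathcal M^1_{v^1}\times\mathcal M^2_{v^2}$. Since $\pi_v$ is proper, $\pi_v^{-1}(\mathcal X^+)$ is the disjoint union of the Białynicki-Birula affine bundles over these components. Counting positive tangent weights gives their ranks:
$$r=w^1\cdot v^2+w'^2\cdot v^1-\langle v^1,v^2\rangle .$$

By (S1) and part (a), the component $(v^1,v^2)$ contributes $t^{E}\,e_{v^1}(g^1)\,e_{v^2}(g^2)$ to $\chi(\Pi_v)$. Here $e_{v^i}(g^i)$ denotes the coefficient in $L_{g^i}$, and
$$E=\delta_v-\delta^1_{v^1}-\delta^2_{v^2}-2r=\Lambda(g^1+\tilde Bv^1,\,g^2+\tilde Bv^2)-\Lambda(g^1,g^2).$$
Applying $\chi$ to Proposition 10 therefore gives
$$t^{-\Lambda(g^1,g^2)}L_{g^1}L_{g^2}=\sum_v\chi(\mathsf I_v)\,L_{g+\tilde Bv}.$$
Formal expansions in the $L_{g+\tilde Bv}$ are unique, so this is the expansion in the basis. Its coefficients lie in $\mathbb N[t^{\pm1}]$. ∎

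## References

- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BZ] A. Berenstein, A. Zelevinsky, *Triangular bases in quantum cluster algebras*, IMRN (2014).
- [Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).
- [CB] W. Crawley-Boevey, *Subrepresentations of general representations of quivers*, Bull. London Math. Soc. 28 (1996).
- [CG] N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.
- [D] B. Davison, *Positivity for quantum cluster algebras*, Ann. of Math. 187 (2018).
- [FL] J. Fei, T. Liu, *Common crystal lattices and upper global bases for quantum cluster algebras*, arXiv:2611.38705.
- [Ke] B. Keller, *Cluster algebras and derived categories*, arXiv:1202.4161.
- [Ki] A. King, *Moduli of representations of finite-dimensional algebras*, Quart. J. Math. 45 (1994).
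- [KQ] Y. Kimura, F. Qin, *Graded quiver varieties, quantum cluster algebras and dual canonical basis*, Adv. Math. 262 (2014).
- [KS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, arXiv:1006.2706.
- [La] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).
- [LLRZ] K. Lee, L. Li, D. Rupel, A. Zelevinsky, *Greedy bases in rank 2 quantum cluster algebras*, PNAS 111 (2014).
- [L1] L. Li, *Nakajima's quiver varieties and triangular bases of rank-2 cluster algebras*, arXiv:2208.12307.
- [L2] L. Li, *Nakajima's quiver varieties and triangular bases of bipartite cluster algebras*, arXiv:2405.08234.
- [Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.
- [MR] S. Meinhardt, M. Reineke, *Donaldson–Thomas invariants versus intersection cohomology of quiver moduli*, arXiv:1411.4062.
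- [N] H. Nakajima, *Quiver varieties and cluster algebras*, Kyoto J. Math. 51 (2011).
- [Q1] F. Qin, *Triangular bases in quantum cluster algebras and monoidal categorification conjectures*, Duke Math. J. 166 (2017).
- [Q2] F. Qin, *Compare triangular bases of acyclic quantum cluster algebras*, Trans. Amer. Math. Soc. 372 (2019).
- [Q3] F. Qin, *Analogs of the dual canonical bases for cluster algebras from Lie theory*, arXiv:2407.02480.
- [S] A. Schofield, *General representations of quivers*, Proc. London Math. Soc. 65 (1992).
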